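\documentclass[leqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\re}{\mathrm{re}}
\newcommand{\im}{\mathrm{im}}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{subsubsection}

\begin{document}

\title{Root systems and hereditary categories over arbitrary fields}
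\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

\subsubsection{}
Indecomposable representations of a quiver are governed by a root system.
For Dynkin quivers this is the theorem of P.~Gabriel \cite{Ga1}.
J.~Bernstein, I.~Gelfand and V.~Ponomarev \cite{BGP} explained it by lifting
simple reflections to functors. Their lift exists only at a sink or a source,
and in general it does not reach all real roots. V.~Kac \cite{K1} nevertheless
proved that, over an algebraically closed field, the dimension vectors of
indecomposable representations are exactly the positive roots of the
associated Kac--Moody algebra, with a single representation for each real root.
W.~Crawley-Boevey \cite{CB3} found the parallel statement for coherent sheaves
on a weighted projective line. Both proofs obtain the missing reflections by
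counting over finite fields.

\subsubsection{}
Over an arbitrary field $k$ both classes of categories become much larger.
Quivers are replaced by finite dimensional hereditary algebras. Weighted
projective lines are replaced by the \emph{exceptional curves} of
H.~Lenzing \cite{Le2}, which are usually noncommutative and correspond to the
canonical algebras of C.~M.~Ringel \cite{R5}. By a theorem of D.~Happel and
I.~Reiten \cite{HR}, every connected Ext-finite hereditary $k$-category with a
tilting object is derived equivalent to a member of one of these two classes.

The problem is to extend Kac's theorem to all such categories. For algebras it
was solved in finite and tame type by V.~Dlab and Ringel \cite{DR1,DR2}, for
two simple modules by Ringel \cite{R1}, and over finite fields by B.~Deng and
J.~Xiao \cite{DX} and by A.~Hubery \cite{Hu}. The survey \cite{Lem} records
the general case as unknown. Recently J.~Fei \cite{Fe} treated species over
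$k_0((t))$, with $k_0$ algebraically closed of characteristic zero. For curves
the domestic and tubular types are well understood (see \cite{Ku}). We know of
no published answer for wild exceptional curves over a general field.

There are three obstacles. A noncommutative division algebra does not remain a
division algebra when specialized to a finite field. An inseparable field
extension destroys heredity on passing to $\bar k$. Finally, a hereditary
algebra need not be the tensor algebra of a species \cite{DR2}, so it may have
no arrows to reverse.

\subsubsection{}
We solve the problem for both classes, with no hypothesis on the field, the
division algebras or the bimodules. The root systems in the following
statement are defined in \ref{Roots} and \ref{CurveRoots}.

\begin{theorem}
Let $k$ be a field. Let $\cH$ be the category of finite dimensional modules
over a finite dimensional hereditary $k$-algebra, or the category of coherent
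sheaves on an exceptional curve over $k$.
\begin{enumerate}
\item The classes in $K_0(\cH)$ of indecomposable objects of $D^b(\cH)$ are
exactly the roots.
\item A real root is the class of only one indecomposable object, up to
isomorphism and even shift.
\item If $k$ is infinite, an imaginary root is the class of infinitely many.
\end{enumerate}
\end{theorem}

This is proved in \ref{AlgebraTheorem} and \ref{CurveTheorem}. The centre of a
connected hereditary artin algebra is a field, so all hereditary artin algebras
are covered.

The main step does not need heredity. Let $E$ be an exceptional object in any
triangulated $k$-category with finite dimensional total Hom spaces. We show
that the number of indecomposable objects of a given class, taken up to even
shift, is invariant under the reflection in $[E]$
(Theorem \ref{ReflectionTheorem}). We deduce this from a statement of linear
algebra: a finite dimensional bimodule and its dual have the same number of
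indecomposable elements up to conjugation (Theorem \ref{Duality}).

\subsubsection{}
Our argument has parallels with the paper of I.~Frenkel, A.~Malkin and M.~Vybornov
\cite{FMV} on Lie algebras of tame quivers. They treat all orientations
together, transport their statement by reflection functors, and settle what
remains by means of embedded Jordan, cyclic and Kronecker quivers. We study
the number of indecomposable objects. A bimodule and its dual play
the part of two orientations. We pass from one to the other by dualizing one
composition factor at a time, and the elementary steps turn out to be of
Jordan, cyclic or Kronecker type. Steps of the last type are moved to the
fundamental region by reflection functors.

The intermediate stages carry an obstruction, given by a moment map. Over an
imperfect field it can survive to the elementary steps as a condition on
reduced traces. Most of Section \ref{SimpleSection} is devoted to this
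condition.

\subsubsection{}
Several ingredients are borrowed. Over a finite field
Theorem \ref{Duality} is a form of the orbit counting lemma used by
Kac \cite{K1}, and the estimates in the fundamental region also go back to him.
The criterion \ref{Flat} imitates Crawley-Boevey's criterion for lifting a
representation to a deformed preprojective algebra \cite{CB2}. The step
\ref{Radical} is a version of regularization in the theory of matrix problems
(see \cite{CB1}). Reflections in exceptional modules, on suitable
subcategories, were introduced by Ringel \cite{R2}. The passage from reflection
invariance to the theorem for curves follows the outline of \cite{CB3}.

\section{Cartan datum, bimodules, and categories}

Throughout the paper $k$ is a field. Algebras and bimodules are finite
dimensional over $k$, and $k$ acts centrally. Categories are essentially small
and $k$-linear. We put $\ZZ_+=\{0,1,2,\dots\}$.

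\subsection{Cartan datum and roots}

\subsubsection{}
A \emph{Cartan datum} is a finite set $I$ with a symmetric bilinear form
$(\,,)$ on $\ZZ[I]$ such that $(i,i)>0$ and $-2(i,j)/(i,i)\in\ZZ_+$ for
$i\neq j$. Two vertices are adjacent if $(i,j)<0$. For a vector $\pi$ with
$(\pi,\pi)>0$ we write
\[
\sigma_\pi(\alpha)=\alpha-\frac{2(\alpha,\pi)}{(\pi,\pi)}\,\pi .
\]
The Weyl group $W_I$ is generated by the $\sigma_i$, $i\in I$.

\subsubsection{}\label{Roots}
The \emph{fundamental region} $\cF$ consists of the nonzero
$\alpha\in\ZZ_+[I]$ with connected support and with $(\alpha,i)\leq 0$ for all
$i$. The sets of real and imaginary roots are
\[
R^{\re}(I)=W_I\,I,\qquad R^{\im}(I)=\pm W_I\,\cF .
\]
These are the roots of the symmetrizable Kac--Moody algebra attached to
$I$ \cite[Chapter 5]{K2}. The next two propositions are standard.

\subsubsection{}\label{Height}
\begin{proposition}
Let $\Sigma\subset\ZZ[I]$ be stable under $\pm W_I$. Suppose that every nonzero
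element of $\Sigma$ has connected support and lies in $\pm\ZZ_+[I]$. Then every
orbit of $\pm W_I$ in $\Sigma$ contains $0$, a positive multiple of some
$i\in I$, or an element of $\cF$.
\end{proposition}

\begin{proof}
Take $\alpha\in\ZZ_+[I]$ in the orbit with the least sum of coordinates. If
$\alpha\notin\cF\cup\{0\}$, then $(\alpha,i)>0$ for some $i$. By minimality
$\sigma_i\alpha\in-\ZZ_+[I]$, so $\alpha$ is a multiple of $i$.
\end{proof}

\subsubsection{}\label{Fundamental}
\begin{proposition}
Let $\alpha\in\cF$.
\begin{enumerate}
\item If $\alpha=\beta+\gamma$ with $\beta,\gamma\in\ZZ_+[I]$ nonzero and
$(\beta,\gamma)\geq0$, then $(\alpha,\alpha)=0$ and $\beta\in\QQ\alpha$.
\item If $(\alpha,\alpha)=0$, then $\alpha$ is orthogonal to
$\ZZ[\Supp\alpha]$, and $(\beta,\beta)>0$ for every
$\beta\in\ZZ[\Supp\alpha]$ outside $\QQ\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
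Write $\beta_i=y_i\alpha_i$ for $i\in\Supp\alpha$. Both statements follow from
the connectedness of the support and the identity
\[
(\beta,\alpha-\beta)=\sum_i y_i(1-y_i)\alpha_i(\alpha,i)
+\frac12\sum_{i\neq j}(i,j)\alpha_i\alpha_j(y_i-y_j)^2 .
\]
Of the axioms of a Cartan datum, only $(i,j)\leq0$ for $i\neq j$ is used.
\end{proof}

\subsection{Bimodules}

\subsubsection{}
Let $B$ be an algebra and $M$ a $B$-bimodule. We write $[b,x]=bx-xb$ and
$B_x=\{b\in B\mid [b,x]=0\}$. An element $x\in M$ is \emph{indecomposable} if
$B_x$ is local, and then $B_x/\rad B_x$ is its \emph{residue algebra}. The
group $B^\times$ acts on $M$ by conjugation. We denote by $\cT(B,M)$ the set of
orbits of indecomposable elements.

The dual $M^*=\Hom_k(M,k)$ is a bimodule with $(b\xi c)(x)=\xi(cxb)$. Thus
$[b,\xi](x)=-\xi([b,x])$.

\subsubsection{}\label{ManyOrbits}
We may regard $M$ as an affine space with an action of the algebraic group
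$B^\times$. The orbit of $x$ has dimension $\dim B-\dim B_x$. If $k$ is
infinite, the $k$-points of a nonempty open subset of $M\otimes\bar k$ are
dense. They cannot, therefore, lie in finitely many orbits of dimension less
than $\dim M$.

\subsubsection{}
We shall compare sets whose elements have residue algebras. We write
$\cU\approx\cV$ if $\cU$ and $\cV$ have the same number of elements in
$\ZZ_+\cup\{\infty\}$ and, when this number is $1$, the two residue algebras
are isomorphic. This is an equivalence relation, and it is compatible with
arbitrary disjoint unions.

\subsubsection{}
For a semisimple algebra $C$ with centre $Z$, let $\Trd:C\to Z$ be the reduced
trace, taken in each simple factor. It is surjective, and its kernel is the
span of the commutators. If $C$ is simple and $0\neq\ell\in Z^*$, the form
$\ell(\Trd(bc))$ is nondegenerate. Consequently
\begin{equation}\label{HomDual}
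\Hom_D(X,Y)^*\cong\Hom_D(Y,X)
\end{equation}
naturally in finite dimensional vector spaces $X,Y$ over a division algebra $D$.

\subsection{Categories and the Euler form}

\subsubsection{}
A triangulated category $\cD$ is \emph{Ext-finite} if
$\bigoplus_n\Hom(X,Y[n])$ is finite dimensional for all $X,Y$. Its Grothendieck
group carries the forms
\[
\langle X,Y\rangle=\sum_n(-1)^n\dim_k\Hom(X,Y[n]),\qquad
(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle .
\]
We call $X$ indecomposable if $\End X$ is local. Its residue algebra is
$\End X/\rad\End X$. Let $\cT_\alpha(\cD)$ be the set of indecomposable objects
of class $\alpha$, up to isomorphism and even shift.

An object $E$ is a \emph{brick} if $\End E$ is a division algebra. It is
\emph{exceptional} if, in addition, $\Hom(E,E[n])=0$ for $n\neq0$. In that case
$\sigma_{[E]}$ is an automorphism of $K_0(\cD)$.

\subsubsection{}
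By a \emph{hereditary category} we mean an abelian category $\cH$ with finite
dimensional $\Hom$ and $\Ext^1$ and with $\Ext^2=0$. Every indecomposable
object of $D^b(\cH)$ is a shift of an object of $\cH$. Hence
$\cT_\alpha(\cH):=\cT_\alpha(D^b(\cH))$ consists of the indecomposable objects
of $\cH$ of class $\alpha$ and the odd shifts of those of class $-\alpha$.

\section{Dual pairs}

In this section we introduce a class of problems which contains the comparison
of $M$ with $M^*$ and is stable under passing to subquotients of $M$.

\subsection{Definition}

\subsubsection{}
A \emph{dual pair} $\cP=(C,N,U,V,\mu)$ consists of
\begin{itemize}
\item an algebra $C$ and a $C$-bimodule $N$;
\item affine spaces $U$ and $V$ over the vector spaces $N$ and $N^*$;
\item $k$-linear derivations $[-,u]:C\to N$ and $[-,v]:C\to N^*$, given for all
$u\in U$, $v\in V$;
\item a map $\mu:U\times V\to C^*$.
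\end{itemize}
We require that $[c,u+n]=[c,u]+[c,n]$ and $[c,v+\nu]=[c,v]+[c,\nu]$ for
$n\in N$, $\nu\in N^*$. Then $g\cdot u=u+[g,u]g^{-1}$ is an action of
$C^\times$ on $U$, and $[gcg^{-1},g\cdot u]=g[c,u]g^{-1}$. The same holds for
$V$. We further require
\begin{align}
\mu(u,v+\nu)(c)&=\mu(u,v)(c)+\nu([c,u]),\label{MuV}\\
\mu(u+n,v)(c)&=\mu(u,v)(c)-[c,v](n),\label{MuU}\\
\mu(u,v)(bc-cb)&=[c,v]([b,u])-[b,v]([c,u]),\label{MuBracket}\\
\mu(g\cdot u,g\cdot v)(gcg^{-1})&=\mu(u,v)(c).\label{MuEquivariant}
\end{align}
The definition is symmetric: $(C,N^*,V,U,-\mu)$ is also a dual pair.

\subsubsection{}\label{Flat}
Put $C_u=\{c\mid[c,u]=0\}$. We call $u$ indecomposable if $C_u$ is local, and
\emph{flat} if $\mu(u,v)=0$ for some $v$. By \eqref{MuV}, the restriction of
$\mu(u,v)$ to $C_u$ does not depend on $v$. The functionals $\nu([-,u])$ fill
the annihilator of $C_u$. Therefore
\[
u\text{ is flat}\iff \mu(u,v)|_{C_u}=0 .
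\]
The same definitions and criterion apply to $V$. We denote by $\cU(\cP)$ and
$\cV(\cP)$ the sets of orbits of flat indecomposable points of $U$ and of $V$.

\subsubsection{}\label{PairTheorem}
The following theorem is proved in this section and the next.

\begin{theorem}
For every dual pair $\cP$ one has $\cU(\cP)\approx\cV(\cP)$.
\end{theorem}

\subsubsection{}\label{Duality}
Before the proof we record the case that we need.

\begin{theorem}
For every algebra $B$ and every $B$-bimodule $M$ one has
$\cT(B,M)\approx\cT(B,M^*)$.
\end{theorem}

\begin{proof}
Take $C=B$, $U=N=M$, $V=M^*$ and $\mu(x,\xi)(c)=\xi([c,x])$. Condition
\eqref{MuBracket} is the Jacobi identity, and the others are clear. All points
are flat, since $\mu(x,0)=\mu(0,\xi)=0$.
\end{proof}

\subsection{Reduction to a simple bimodule}

We prove Theorem \ref{PairTheorem} by induction on $\dim N$, for all algebras
$C$ together. The case $N=0$ is trivial.

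\subsubsection{}
\begin{proposition}
The induction step holds if $N$ has a subbimodule $N'\neq0,N$.
\end{proposition}

\begin{proof}
Let $N'^\perp\subset N^*$ be the annihilator of $N'$. For a point
$z=(u+N',v+N'^\perp)$ of $U/N'\times V/N'^\perp$ put
\[
C_z=\{c\mid [c,u]\in N',\ [c,v]\in N'^\perp\}.
\]
By \eqref{MuV} and \eqref{MuU}, the restriction of $\mu(u,v)$ to $C_z$ depends
only on $z$. Let $\mathcal Z$ be the set of $C^\times$-orbits of those $z$ for
which $C_z$ is local and this restriction is zero.

Both $\cU(\cP)$ and $\mathcal Z$ map to the set of orbits in $U/N'$. The
stabilizer of a coset $u_0+N'$ is the group of units of
$C'=\{c\mid[c,u_0]\in N'\}$. The data
\[
\cP'=(C',\ N',\ u_0+N',\ V/N'^\perp,\ \mu|_{C'})
\]
form a dual pair. In $\cP'$ the centralizer of $u$ is $C_u$, and that of
$v+N'^\perp$ is $C_z$ for $z=(u_0+N',v+N'^\perp)$. By \ref{Flat}, the two
fibres over the orbit of $u_0+N'$ are thus $\cU(\cP')$ and $\cV(\cP')$.
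Induction gives $\cU(\cP)\approx\mathcal Z$.

In the same way $\mathcal Z$ and $\cV(\cP)$ map to the set of orbits in
$V/N'^\perp$. Their fibres are $\cU(\cP'')$ and $\cV(\cP'')$, where
\[
\cP''=(C'',\ N/N',\ U/N',\ v_0+N'^\perp,\ \mu|_{C''}),\qquad
C''=\{c\mid[c,v_0]\in N'^\perp\}.
\]
Hence $\mathcal Z\approx\cV(\cP)$.
\end{proof}

\subsubsection{}\label{Radical}
\begin{proposition}
If Theorem \ref{PairTheorem} holds whenever $N$ is simple and $C$ is
semisimple, then it holds whenever $N$ is simple.
\end{proposition}

\begin{proof}
The radical $J$ of $C$ annihilates $N$ and $N^*$ on both sides. So
$j\mapsto[j,u]$ is a bimodule map $J\to N$ which does not depend on $u$. It is
zero or surjective, and the same is true of $j\mapsto[j,v]$.

Suppose that $[J,u]=N$. Since $(1+j)\cdot u=u+[j,u]$, the group $1+J$ is
transitive on $U$. Moreover $C_u+J=C$. By \eqref{MuV} the map
$v\mapsto\mu(u,v)$ is injective. Hence $\mu^{-1}(0)$ is empty or a single
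orbit. In the first case there are no flat points. In the second let
$\mu(u,v)=0$. For $c\in C_u$, \eqref{MuBracket} shows that $[c,v]$ annihilates
$[C,u]=N$. Thus $C_u\subset C_v$, and both algebras map onto $C/J$ with
nilpotent kernel. So $u$ and $v$ are indecomposable exactly when $C$ is local,
and then both have residue algebra $C/J$. The case $[J,v]=N^*$ is symmetric.

Suppose that both maps are zero. Then $J$ lies in every centralizer, and
$\mu(u,v)|_J$ is constant. If this constant is nonzero, there are no flat
points. If it is zero, all the data descend to $C/J$, with the same orbits,
flat points and residue algebras.
\end{proof}

\section{Simple bimodules}\label{SimpleSection}

\setcounter{subsubsection}{-1}
\subsubsection{}
Throughout this section $\cP$ is a dual pair with $C$ semisimple and $N$
simple, and $Z$ is the centre of $C$. We have $N=e_1Ne_2$ for primitive central
idempotents $e_1,e_2$. Any other primitive central idempotent $e$ satisfies
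$[e,u]=e[e,u]+[e,u]e=0$ and likewise $[e,v]=0$, and then no point is
indecomposable. This leaves three types.
\begin{itemize}
\item \emph{Jordan type}: $C$ is simple and $[Z,N]=0$.
\item \emph{Cyclic type}: $C$ is simple and $[Z,N]\neq0$.
\item \emph{Kronecker type}: $C=C_1\times C_2$ with $C_i=Ce_i$.
\end{itemize}

\subsection{Jordan type}

\subsubsection{}
For infinite $k$ the following proposition, together with its mirror image,
settles the Jordan type. Finite fields are treated in \ref{Transpose}.

\begin{proposition}
Let $\cP$ be of Jordan type and $k$ infinite. If $\cU(\cP)$ is not empty, then
$\cV(\cP)$ is infinite.
\end{proposition}

\begin{proof}
Fix $u,v$ with $u$ indecomposable and $\mu(u,v)=0$.

\emph{Step 1. Points of $V$ as modules.}
The simple algebra $C\otimes_ZC^{\mathrm{op}}$ has only one simple module, so
we may identify $N$ with $C$. The derivation $[-,u]$ of $C$ preserves $Z$ and
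commutes with $\Trd$, as one sees over a separable splitting field. Its
restriction to $Z$ kills $1$, hence is not surjective. Choose
$0\neq\ell\in Z^*$ vanishing on $[Z,u]$, and put
$\zeta=\ell\circ\Trd\in N^*$. Then
\begin{equation}\label{Zeta}
[C,\zeta]=0,\qquad \zeta([C,u'])=0\quad\text{for all }u'\in U .
\end{equation}
We identify $C$ with $N^*$ by $c\mapsto c\zeta$.

Write $C=M_m(D)$ with $D$ a division algebra. Derivations of $M_m(k)$ are
inner, so some $v_0\in V$ commutes with $M_m(k)$. Then $[-,v_0]$ acts entrywise
by a derivation $\partial$ of $D$. To $v'=v_0+a$ we attach the operator
$t_{v'}(y)=ay-\partial y$ on the space of columns $D^m$. One has
$[c,v']=ct_{v'}-t_{v'}c$. Thus the orbits in $V$ are the isomorphism classes of
right modules of $D$-dimension $m$ over the principal ideal domain $D[t]$ with
$td-dt=\partial d$, and centralizers are endomorphism rings.

For two modules $Y,Y'$ of finite $D$-dimension, $\Hom(Y,Y')$ and $\Ext^1(Y,Y')$
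are the kernel and the cokernel of the operator $f\mapsto ft-tf$ on
$\Hom_D(Y,Y')$. So they have equal dimensions. In particular there are no
extensions between nonisomorphic simple modules, and for a simple $R$ the space
$\Ext^1(R,R)$ is one-dimensional over $\End R$ on either side. It follows that
every indecomposable module is uniserial, with all composition factors
isomorphic \cite[\S8]{Ga2}.

\emph{Step 2. Diagonalizing $u$.}
Let $Y_1\oplus\dots\oplus Y_r$ be a decomposition of the module $v$, with
projections $f_i\in C_v$. Derivations of $\bigoplus kf_i$ are inner. Hence
there is $n\in\bigoplus_{i\neq j}f_iNf_j$ such that $u'=u+n$ commutes with all
$f_i$. We claim that
\begin{equation}\label{Diagonal}
\mu(u',v)(c)=-[c,v](n)=0\qquad\text{for all }c\in C .
\end{equation}
The first equality is \eqref{MuU}. If $c\in f_iCf_i$, then
$[c,v]\in f_iN^*f_i$ annihilates $n$. If $c\in f_iCf_j$ with $i\neq j$, then
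$c=f_ic-cf_i$, and $\mu(u',v)(c)=0$ by \eqref{MuBracket}.

\emph{Step 3. All composition factors of $v$ are isomorphic.}
Otherwise apply Step~2 to a nontrivial decomposition $Y_1\oplus Y_2$ whose
summands have no common composition factor. There are no extensions between
them, so $[C,v]$ contains $f_1N^*f_2+f_2N^*f_1$. Then \eqref{Diagonal} gives
$n=0$. Hence $f_1\in C_u$, a contradiction.

\emph{Step 4. Gluing.}
Apply Step 2 to a decomposition into uniserial summands. Let $Y,Y'$ be
uniserial with the same composition factor. By heredity the map
$\Ext^1(Y',Y)\to\Ext^1(\operatorname{soc}Y',\operatorname{top}Y)$ is
surjective, and an extension with nonzero image is uniserial. By induction we
find $\nu\in\bigoplus_{i<j}f_iN^*f_j$ such that $v'=v+\nu$ is uniserial.
Endomorphisms of $v'$ preserve all its submodules, so
$C_{v'}\subset\bigoplus_{i\leq j}f_iCf_j$. For $c\in C_{v'}$ we obtain
\[
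\mu(u',v')(c)=\nu([c,u'])=0,
\]
because $\nu$ annihilates $\bigoplus_{i\leq j}f_iNf_j$. Thus $v'$ is flat and
indecomposable.

By \eqref{Zeta} the same is true of $v'+\gamma\zeta$ for every $\gamma\in k$.
The $k$-linear operators $t_{v'+\gamma\zeta}=t_{v'}+\gamma$ have infinitely
many different spectra, so these points lie in infinitely many orbits.
\end{proof}

\subsection{Linear pairs}

\subsubsection{}\label{Linear}
We call $\cP$ \emph{linear} if there are $u_0$ and $v_0$ which commute with all
of $C$. This holds if $k$ is finite, since $C$ is then separable. It also holds
in the cyclic and Kronecker types. Indeed, take $z\in Z$ with $\ad z\neq0$ on
$N$. By Schur's lemma $\ad z$ is bijective, so $[z,u_0]=0$ for some $u_0$.
Applying $[-,u_0]$ to $zc=cz$ gives $[z,[c,u_0]]=0$, whence $[c,u_0]=0$. The
point $v_0$ is found in the same way.

Using $u_0$ and $v_0$ as origins we identify $U$ with $N$ and $V$ with $N^*$.
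By \eqref{MuBracket}, $\mu(u_0,v_0)=\ell\circ\Trd$ for some $\ell\in Z^*$. A
point $x$ of $N$ or $N^*$ is flat if and only if $\Trd C_x\subset\Ker\ell$.

For an additive subgroup $\Theta\subset Z$, let $\cU(\Theta)$ and $\cV(\Theta)$
be the sets of orbits of indecomposable $x$ with $\Trd C_x\subset\Theta$, in
$N$ and in $N^*$ respectively. It remains to prove that, for linear pairs,
\begin{equation}\label{Goal}
\cU(\Theta)\approx\cV(\Theta)\qquad\text{for every }\Theta .
\end{equation}
The subalgebra $\{z\in Z\mid[z,N]=0\}$ is a field. Replacing $k$ by this field
changes neither the bimodule $N^*$, up to isomorphism, nor the statement
\eqref{Goal}. So we assume from now on that
\begin{equation}\label{Central}
\{z\in Z\mid[z,N]=0\}=k .
\end{equation}

\subsubsection{}\label{Transpose}
\begin{proposition}
The statement \eqref{Goal} holds if $k$ is finite. It also holds in the
Kronecker type if one factor of $C$ is a field and the other has degree $2$
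over its centre.
\end{proposition}

\begin{proof}
In both cases $C$ has a $Z$-linear anti-automorphism $\iota$, given by
transposition or by quaternionic conjugation. The rule
$a\cdot\xi\cdot b=\iota(b)\xi\iota(a)$ makes $N^*$ a simple bimodule with the
same annihilator in $Z\otimes Z$ as $N$. This annihilator is a maximal ideal,
and the corresponding quotient of $C\otimes C^{\mathrm{op}}$ is simple. So
there is a linear bijection $\phi:N\to N^*$ with
$\phi(anb)=\iota(b)\phi(n)\iota(a)$. It respects orbits,
$C_{\phi(u)}=\iota(C_u)$, and $\Trd\circ\iota=\Trd$. The residue algebras are
commutative, being finite or embedded in the commutative factor of $C$, so
they are preserved.
\end{proof}

For the rest of this section $k$ is infinite, and $\cP$ is of cyclic or
Kronecker type.

\subsubsection{}\label{Unfold}
Let $K\subset\bar k$ be the separable closure of $k$ and $\Gamma$ its Galois
group. Then
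\[
C\otimes K=\prod_{a\in\tilde I}M_{n_a}(Z_a),\qquad
N\otimes K=\bigoplus_{a,b\in\tilde I}M_{n_a\times n_b}(N_{ab}).
\]
Here $Z_a\subset\bar k$ is purely inseparable over $K$, and $N_{ab}$ is a
$Z_a$-$Z_b$-bimodule. Elements of $N\otimes K$ are representations of dimension
$\tilde\alpha=(n_a)$ of a species with vertex set $\tilde I$. Its symmetric
form is
\[
(\beta,\gamma)=2\sum_a[Z_a:K]\beta_a\gamma_a
-\sum_{a,b}\dim_KN_{ab}\,(\beta_a\gamma_b+\beta_b\gamma_a).
\]
Its graph is connected by \eqref{Central}. Since $N$ is simple, $\Gamma$ is
transitive on the pairs $(a,b)$ with $N_{ab}\neq0$. It is also transitive on
the set $\tilde I_i$ of vertices coming from a simple factor $C_i$. For
$a\in\tilde I_i$ the number $n_a$ is the degree $n_i$ of $C_i$ over its centre
$Z_i$. In the cyclic type we put $C_1=C$.

By symmetry, for $a\in\tilde I_i$ the number $(\tilde\alpha,a)$ is a positive
multiple of $\dim C-\dim N$ in the cyclic type, and of $2\dim C_i-\dim N$ in
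the Kronecker type.

\subsubsection{}
Let $Y$ be an indecomposable representation of this species, of dimension
$\beta$. Its residue algebra $E_Y$ is a purely inseparable field extension of
$K$, so it is a subfield of $\bar k$ in a unique way. An endomorphism with
residue $e$ has $e$ as its only eigenvalue. Therefore
\begin{equation}\label{TraceFormula}
\Trd\End Y=\{(\beta_ae)_{a\in\tilde I}\mid e\in E_Y\}.
\end{equation}
If $u\in N$ is indecomposable, the isomorphism classes of the indecomposable
summands $Y$ of $u\otimes K$ form one $\Gamma$-orbit. The space
$(\Trd C_u)\otimes K$ is the sum of the corresponding spaces
\eqref{TraceFormula}.

\subsection{Cyclic type}

\subsubsection{}
Write $C=M_m(D)$ and $N=M_m(N_0)$, where $N_0$ is a $D$-bimodule. In particular
$\dim N\geq\dim C$. Strict inequality is considered in \ref{WildSection}.

\begin{proposition}
In the cyclic type, \eqref{Goal} holds if $\dim N=\dim C$.
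\end{proposition}

\begin{proof}
Here $N_0=Dx$, where $xd=\varphi(d)x$ for an automorphism $\varphi$ of $D$.
Inside the skew Laurent ring $C[x^{\pm1}]$ we have $N=Cx$ and $N^*=Cx^{-1}$.
Their elements are semilinear operators on $D^m$. By Fitting's lemma an
indecomposable one is invertible or nilpotent.

Inversion matches the invertible elements of $N$ and $N^*$, and it preserves
centralizers. On each side there is one orbit of indecomposable nilpotent
elements. Representatives are $J_mx$ and $J_m^tx^{-1}$, where $J_m$ is the
nilpotent Jordan block. Their centralizers are upper and lower triangular
respectively. In both, the possible diagonals are
$(\varphi^{m-1}d,\dots,\varphi d,d)$ with $d\in D$. So the two centralizers
have the same traces and the same residue algebra.
\end{proof}

\subsection{Kronecker type}

\subsubsection{}\label{BGP}
Write $C_i=\End_{D_i}(X_i)$ and
$N=\Hom_{D_1}(P_{12}\otimes_{D_2}X_2,X_1)$, where $P_{12}$ is a simple
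$D_1$-$D_2$-bimodule. Put $P_{21}=P_{12}^*$. By \eqref{HomDual}, the elements
of $N$ and $N^*$ are the representations of dimension
$\alpha=(\dim X_1,\dim X_2)$ of the two orientations of the species
$(D_1,D_2,P_{12},P_{21})$. We now let $\alpha$ vary, and write
$\cU_\alpha(\Theta)$ and $\cV_\alpha(\Theta)$. These sets are empty if $\alpha$
has a negative coordinate.

Each vertex $i$ is a sink or a source, and the reflection functor $\cS_i$
interchanges the two orientations. It is a bijection on the indecomposable
representations other than the simple one at $i$. It preserves their
endomorphism rings and acts on their dimensions by $\sigma_i$ \cite{DR1}.

Let $X'=\cS_iX$, and let $j$ be the other vertex. Then $X'_j=X_j$, while $X_i$
and $X_i'$ are the two ends of a short exact sequence with middle term
$P_{ij}\otimes X_j$. The map $f\mapsto\Trd(1\otimes f)$ on $\End X_j$ kills
commutators. Hence it equals $\rho_i\circ\Trd$ for a linear map
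$\rho_i:Z_j\to Z_i$, which does not depend on $X_j$. Corresponding
endomorphisms $f$ of $X$ and $f'$ of $X'$ therefore satisfy
\[
\Trd f'_j=\Trd f_j,\qquad \Trd f'_i=\rho_i(\Trd f_j)-\Trd f_i .
\]
These formulas define an involution $s_i$ of $Z$, the same for both
orientations. For nonnegative $\alpha\neq i$ we obtain
\[
\cU_\alpha(\Theta)\approx\cV_{\sigma_i\alpha}(s_i\Theta),\qquad
\cV_\alpha(\Theta)\approx\cU_{\sigma_i\alpha}(s_i\Theta).
\]
If $\alpha$ is a simple root, \eqref{Goal} is trivial. By induction on the sum
of coordinates we may thus assume that $\alpha\in\cF$, that is,
\begin{equation}\label{Dominant}
\dim N\geq2\dim C_1,\qquad \dim N\geq 2\dim C_2 .
\end{equation}

\subsubsection{}
\begin{proposition}
Under \eqref{Dominant}, the statement \eqref{Goal} holds if $\dim N=\dim C$.
\end{proposition}

\begin{proof}
Both inequalities \eqref{Dominant} are equalities. So $\sigma_i\alpha=\alpha$,
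and $(\tilde\alpha,a)=0$ for all $a\in\tilde I$. Each $\cS_i$ is a bijection
from $\cT(C,N)$ to $\cT(C,N^*)$. It suffices to show that one of them preserves
$\Trd C_u$.

The functor $\cS_i$ commutes with extension of scalars. It carries each
indecomposable summand $Y$ of $u\otimes K$, of dimension $\beta$, to a
representation with the same field $E_Y$ and with dimension
$\beta'=\prod_{a\in\tilde I_i}\sigma_a(\beta)$.

Suppose first that $\tilde I_i=\{a\}$ for some $i$. The summands $Y$ are
conjugate, so they give the same number $(\beta,a)$. These numbers add up to
$(\tilde\alpha,a)=0$. Hence $\beta'=\beta$, and \eqref{TraceFormula} applies.

Otherwise, by connectedness and symmetry, every vertex has at least two
neighbours. The equations $(\tilde\alpha,a)=0$ give $2n_1\geq2n_2$ and
$2n_2\geq2n_1$. So every vertex has exactly two neighbours, and each nonzero
$N_{ab}$ is one-dimensional over $Z_a$ and over $Z_b$. The fields $Z_a$ then
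coincide and act centrally, so they equal $K$ by \eqref{Central}. Our species
is thus a polygon with alternating orientation. Its indecomposable
representations with nonconstant dimension vector are string modules, and they
have $E_Y=K$.

Take $i=1$. If $\beta$ is constant, then $\beta'=\beta$ and we are done. Let
$\beta$ be nonconstant. Since the summands are conjugate,
$\sum_{a\in\tilde I_1}\beta_a=\sum_{a\in\tilde I_2}\beta_a$; call this number
$l$. A string of dimension $2l$ is determined by its middle edge, and $\Gamma$
is transitive on the edges. So the dimension vectors of the summands of
$u\otimes K$ are exactly those of all strings of dimension $2l$. The vector
$\beta'$ is nonconstant and agrees with $\beta$ on $\tilde I_2$. Hence the same
description, with the same $l$, holds for $\cS_1u$. Now apply
\eqref{TraceFormula}.
\end{proof}

\subsection{Wild bimodules}\label{WildSection}

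\subsubsection{}
It remains to consider $\dim N>\dim C$, where in the Kronecker type we assume
\eqref{Dominant}. We exclude the second case of Proposition \ref{Transpose},
which is already settled. By \ref{Unfold}, $\tilde\alpha$ lies in the
fundamental region and $(\tilde\alpha,\tilde\alpha)<0$.

\begin{proposition}
For all $u\in N$ outside a proper closed subset of $N\otimes\bar k$, the
centralizer $C_u$ is a field and $\Trd C_u=\Trd k$.
\end{proposition}

\begin{proof}
For $f\in C\otimes K$ we denote by $C^f$ and $N^f$ the subspaces of
$C\otimes K$ and $N\otimes K$ commuting with $f$. The elements of
$N\otimes\bar k$ which commute with a conjugate of $f$ form a constructible
set of dimension at most $\dim C-\dim C^f+\dim N^f$.

\emph{Step 1.} Let $f\neq0,1$ satisfy $f^2=f$ or $f^2=0$. There are finitely
many conjugacy classes of such elements. If $\beta$ is the vector of ranks of
$f$, then in both cases
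\[
\dim C-\dim C^f+\dim N^f=\dim N+(\beta,\tilde\alpha-\beta)<\dim N
\]
by Proposition \ref{Fundamental}. So for $u$ outside a proper closed subset,
$C_u\otimes K$ is a division algebra. This means that $C_u$ is a purely
inseparable field extension of $k$. From now on we consider only such $u$.

In characteristic zero we are done. Let the characteristic be $p$. If $p$
divides every $n_i$, then $\Trd C_u=0$ by \eqref{TraceFormula}, and we are done
again. The rest of the proof does not use the orientation, so we may assume
that $p\nmid n_1$. We shall show that $C_u=k$ for general $u$.

\emph{Step 2.} Suppose that $C_u\neq k$, and choose $f\in C_u\setminus k$ with
$f^p\in k$. The element $e=n_1^{-1}\Trd f_1$ of $Z_1$ satisfies $e^p=f^p$. If
$f^p=z^p$ with $z\in Z$, then $\ad z$ is nilpotent on $N$, hence zero. By
\eqref{Central} we would get $z\in k$, and then $f=z$, which is false. So we
are in the Kronecker type, and $f^p$ is not a $p$-th power in $Z_2$. It is not
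a $p$-th power in the separable extensions $Z_b$, $b\in\tilde I_2$, either.

Fix a $k$-linear complement $E'$ of $k$ in $\{e\in Z_1\mid e^p\in k\}$, and put
$z_i=[Z_i:k]$. Then $\dim E'\leq z_1-1$. Subtracting a scalar from $f$, we may
assume that $e\in E'$. Over $K$, the element $f$ is conjugate to an element
$f(e)$ with the following components.
\begin{itemize}
\item At $a\in\tilde I_1$: the matrix $e+\nu_a$, where $\nu_a$ is a nilpotent
Jordan matrix with $\nu_a^p=0$.
\item At $b\in\tilde I_2$: a direct sum of companion matrices of $X^p-e^p$.
\end{itemize}
In particular $p\mid n_2$. There are finitely many choices of $(\nu_a)$. For
each of them $f(e)$ is a polynomial function of the coordinates of $e\in E'$.

\emph{Step 3.} A matrix intertwining a companion block with $e+\nu_a$ is
determined by its value on a cyclic vector (or covector), and this value is
arbitrary. Hence $\dim N^{f(e)}=(\dim N)/p$. In the same way the second factor
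contributes $(\dim C_2)/p$ to $\dim C^{f(e)}$.

Let $(m_1,\dots,m_p)$ be the partition conjugate to the Jordan type of $\nu_a$.
The centralizer of $\nu_a$ has dimension $\sum m_r^2$ over $Z_a$. The $m_r$ are
not all equal, so
\[
p\sum_rm_r^2-n_1^2=\sum_{r<s}(m_r-m_s)^2\geq p-1 .
\]
Thus $p\dim C^{f(e)}\geq\dim C+(p-1)z_1$.

These two conditions on dimensions define a locally closed subset of
$E'\otimes\bar k$. Letting $e$ run over it, we see that the $u$ with
$C_u\neq k$ lie in a constructible set of dimension at most
\begin{multline*}
z_1-1+\dim C-\frac{\dim C+(p-1)z_1}{p}+\frac{\dim N}{p}\\
=\dim N-1+\frac{z_1-(p-1)(\dim N-\dim C)}{p}.
\end{multline*}

\emph{Step 4.} It remains to exclude the inequality
\begin{equation}\label{Small}
(p-1)(\dim N-\dim C)<z_1 .
\end{equation}
By \ref{Unfold}, $\dim N=gz_1n_1n_2=hz_2n_1n_2$ with positive integers $g,h$.
By \eqref{Dominant},
\[
2(\dim N-\dim C)\geq\dim N-2\dim C_1=z_1n_1(gn_2-2n_1)\geq0 .
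\]
So \eqref{Small} implies $(p-1)n_1(gn_2-2n_1)<2$. If $p$ is odd, then
$gn_2-2n_1$ is prime to $p$, hence positive, which is a contradiction. If
$p=2$, this number is even, hence zero. Then
\[
\dim N-\dim C=\dim C_1-\dim C_2=z_1n_1^2\Bigl(1-\frac4{gh}\Bigr).
\]
The left side is positive, so $gh\geq5$, and \eqref{Small} gives $n_1^2<5$. As
$n_1$ is odd and $n_2$ is even, we get $n_1=1$ and $n_2=2$. This is the case we
have excluded.
\end{proof}

\subsubsection{Proof of Theorem \ref{PairTheorem}}
The last proposition applies equally to $N^*$. Every centralizer contains $k$.
So if $\Trd k\not\subset\Theta$, both sides of \eqref{Goal} are empty.
Otherwise both are infinite, by \ref{ManyOrbits}. This was the last remaining
case. \qed

\subsubsection{Remark}
The excluded case is a true exception. Let $k$ have characteristic $2$, and let
$Z_1/k$ be an extension of degree $8$ all of whose squares lie in $k$. Take
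$C=Z_1\times M_2(k)$ and $N=\Hom_k(k^2,Z_1)$. The plane spanned by
$y_1,y_2\in Z_1$ is stable under multiplication by $y_2/y_1$. So no element of
$N$ has centralizer $k$.

\section{Reflections}

\subsection{Subspaces of complementary dimension}

\subsubsection{}\label{Complement}
Let $D$ be a division algebra, and let $H=\bigoplus_{n\in\ZZ}H_n$ be a finite
dimensional graded right $D$-space. Let a nonzero algebra $A$ act on the left
on each $H_n$ by $D$-linear maps. Put $h=(\dim_DH_n)_n$. For $r=(r_n)$, let
$\mathcal G_r$ be the set of $A^\times$-orbits of those graded subspaces
$H'\subset H$ of dimension $r$ for which the algebra
$\{a\in A\mid aH'\subset H'\}$ is local.

\begin{proposition}
For $0\leq r\leq h$ one has $\mathcal G_r\approx\mathcal G_{h-r}$.
\end{proposition}

\begin{proof}
Put
\begin{equation}\label{SubspaceBimodule}
B=A\times\prod_n\End_D(D^{r_n}),\qquad M=\bigoplus_n\Hom_D(D^{r_n},H_n).
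\end{equation}
An indecomposable $x\in M$ is injective, since a projection onto its kernel
would be a nontrivial idempotent in $B_x$. For injective $x$, the algebra $B_x$
is isomorphic to the stabilizer in $A$ of the image of $x$. Thus
$\cT(B,M)=\mathcal G_r$.

By \eqref{HomDual}, $M^*=\bigoplus_n\Hom_D(H_n,D^{r_n})$. Its indecomposable
elements are surjective, and taking kernels gives
$\cT(B,M^*)=\mathcal G_{h-r}$. Now apply Theorem \ref{Duality}.
\end{proof}

\subsection{Reflection in an exceptional object}

\subsubsection{}\label{ReflectionTheorem}
\begin{theorem}
Let $E$ be an exceptional object in an Ext-finite triangulated category $\cD$.
Then $\cT_\alpha(\cD)\approx\cT_{\sigma_{[E]}\alpha}(\cD)$ for every
$\alpha\in K_0(\cD)$.
\end{theorem}

\begin{proof}
Put $D=\End E$. For an object $X$, choose $D$-bases of the spaces
$\Hom(X,E[n])$. They define a morphism from $X$ to a finite sum of shifts of
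$E$, and hence a triangle
\[
G\xrightarrow{\ x\ }Y\longrightarrow X\longrightarrow G[1]
\]
with $G=\bigoplus_nE[n]^{r_n}$ and $\Hom(Y,E[n])=0$ for all $n$. Because of
this vanishing, a morphism $X\to X'$ extends uniquely to a morphism of such
triangles. The resulting functor $X\mapsto(G,Y,x)$ is full and dense by the
axioms of a triangulated category. A morphism $X\to X'$ in its kernel vanishes
on $Y$ and factors through $Y'$, so the kernel has square zero. Hence the
functor is a bijection on isomorphism classes, and it preserves
indecomposability and residue algebras.

The indecomposable objects with $Y=0$ are $E$ and $E[1]$, up to even shift.
Their classes are interchanged by $\sigma_{[E]}$.

Fix $Y\neq0$, and put $A=\End Y$ and $H_n=\Hom(E[n],Y)$. The morphisms $x$ form
the bimodule \eqref{SubspaceBimodule}. So the indecomposable objects with given
$Y$ and $r$ are classified by $\mathcal G_r$. Their class is
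\[
\alpha(Y,r)=[Y]-\sum_n(-1)^nr_n[E].
\]
Since $([Y],[E])=\dim D\cdot\sum_n(-1)^nh_n$, we have
$\sigma_{[E]}\alpha(Y,r)=\alpha(Y,h-r)$.

By Ext-finiteness, even shifts act freely on the isomorphism classes of nonzero
$Y$. Choose one $Y$ in each orbit, and take the disjoint union of the relations
$\mathcal G_r\approx\mathcal G_{h-r}$ over all $(Y,r)$ with
$\alpha(Y,r)=\alpha$.
\end{proof}

\section{Hereditary algebras}

\subsection{General objects and bricks}

The two propositions of this subsection produce indecomposable objects in the
fundamental region. They will be used for curves as well, so we state them for
a hereditary category $\cH$.

\subsubsection{}\label{General}
An object $X$ is \emph{rigid} if $\Ext^1(X,X)=0$. We call it \emph{general} if
$\Ext^1(X',X'')=0$ whenever $X\cong X'\oplus X''$. The middle term of a
nonsplit extension of $X'$ by $X''$ has an endomorphism ring of smaller
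dimension than that of $X'\oplus X''$ \cite[2.3]{R4}. So in a subcategory
closed under extensions and summands, an object with the least $\dim\End$ in
its class is general.

\begin{proposition}
Let $Y,T$ be general objects with $\Hom(Y,T)=\Ext^1(Y,T)=0$. Consider the
extensions $0\to Y\to X\to T\to0$.
\begin{enumerate}
\item Each direct summand of $X$ is an extension of a summand of $T$ by a
summand of $Y$.
\item Some $X$ is general.
\item Let $k$ be infinite and $Y,T$ rigid. Then either some $X$ is rigid, or
infinitely many nonisomorphic $X$ are general.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B=\End Y\times\End T$ and $M=\Ext^1(T,Y)$, and let $X_\eta$ be the middle
term of $\eta\in M$. Every morphism $X_\eta\to X_{\eta'}$ preserves $Y$. This
gives (1). It also shows that isomorphism classes correspond to
$B^\times$-orbits, and that $\dim\End X_\eta=\dim B_\eta+\dim\Hom(T,Y)$.

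Let $\dim B_\eta$ be minimal, and let $X_\eta=X'\oplus X''$. Decompose $Y$ and
$T$ accordingly. Since $\Ext^1(T',T'')=\Ext^1(Y',X'')=0$, the map
$\Ext^1(T',Y'')\to\Ext^1(X',X'')$ is surjective. If some $\eta_1$ had nonzero
image, $X_{\eta+\eta_1}$ would be a nonsplit extension of $X'$ by $X''$,
contrary to minimality. This proves (2).

If $Y$ and $T$ are rigid, computing $\langle X_\eta,X_\eta\rangle$ gives
\[
\dim\Ext^1(X_\eta,X_\eta)=\dim M-\dim B+\dim B_\eta .
\]
The $\eta$ with minimal $\dim B_\eta$ are the $k$-points of a nonempty open
subset. So (3) follows from \ref{ManyOrbits}.
\end{proof}

\subsubsection{}\label{Bricks}
The next proposition is due to Ringel \cite{R1,R3} for length categories. We
repeat the proof because we also need it for vector bundles. Consider a class
of objects of $\cH$ closed under subobjects and extensions. Suppose that an
additive function $\cH\to\ZZ_+$, called the \emph{size}, is positive on the
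nonzero objects of this class. The size will be the length for modules and the
rank for bundles.

\begin{proposition}
Let $X$ be an indecomposable object of the class.
\begin{enumerate}
\item If $X$ is not a brick, it contains a brick $Y$ of smaller size with
$\langle Y,Y\rangle\leq0$. One obtains $Y$ from $X$ by repeatedly passing to a
summand of the kernel of an endomorphism.
\item If $X$ is a brick and $\Ext^1(X,X)\neq0$, then for each $m\geq1$ there is
an indecomposable object $X^{(m)}$ with $[X^{(m)}]=m[X]$, which determines $X$
up to isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take a nonzero nilpotent endomorphism $f$ whose image $Q$ has minimal size.
Then $f^2=0$, so $Q$ projects nontrivially to an indecomposable summand $Y$ of
$\Ker f$. By minimality $Q\to Y$ is injective. We have $\Ext^1(Q,Y)\neq0$, for
otherwise $Y$ would split off from $X$. By heredity $\Ext^1(Y,Y)\neq0$. If $Y$
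is not a brick we repeat the construction. A brick with self-extensions
satisfies $\langle Y,Y\rangle\leq0$.

(2) The objects filtered by copies of $X$ form an exact abelian subcategory
with the single simple object $X$. Let $X^{(m)}$ have length $m$ and simple top
in this subcategory. It contains $X$, so $\Ext^1(X^{(m)},X)\neq0$ by heredity.
A nonsplit extension $X^{(m+1)}$ again has simple top. One recovers $X$ as a
nonzero image of least size of an endomorphism of $X^{(m)}$.
\end{proof}

\subsection{Indecomposable modules}

\subsubsection{}\label{AlgebraTheorem}
Let $\Lambda$ be a hereditary algebra with simple modules $S_i$, $i\in I$. Its
Ext-quiver has no oriented cycles. So the $S_i$ are exceptional, and the form
$(\,,)$ on $K_0(\Lambda)=\ZZ[I]$ is a Cartan datum.

\begin{theorem}
Let $\alpha\in\ZZ_+[I]$.
\begin{enumerate}
\item There is an indecomposable $\Lambda$-module of class $\alpha$ if and only
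if $\alpha$ is a root.
\item If $\alpha\in W_I\,i$, this module is unique up to isomorphism, and its
residue algebra is isomorphic to $\End S_i$.
\item If $\alpha$ is an imaginary root and $k$ is infinite, there are
infinitely many such modules.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{ReflectionTheorem}, $\cT_\alpha\approx\cT_{w\alpha}$ for
$w\in W_I$. Since $\cT_i=\{S_i\}$, we get (2). The set of $\alpha$ with
$\cT_\alpha\neq\emptyset$ satisfies the hypothesis of Proposition \ref{Height}.
It contains neither $0$ nor $mi$ with $m>1$. So it consists of roots.

It remains to show that for $\alpha\in\cF$ the set $\cT_\alpha$ is nonempty,
and is infinite if $k$ is. By \ref{General}, every $\beta\in\ZZ_+[I]$ is the
class of a general module. For infinite $k$ we claim that $\beta$ is the class
of a rigid module or of infinitely many general modules. Choose
$i\in\Supp\beta$ with $\Ext^1(S_i,S_j)=0$ for all $j\in\Supp\beta$. Apply
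Proposition \ref{General} to $Y=S_i^{\beta_i}$ and to modules $T$ of class
$\beta-\beta_ii$. As the middle term determines $T$, the claim follows by
induction on the support. No rigid module has class $\alpha$, because
$(\alpha,\alpha)\leq0$.

If a general module of class $\alpha$ splits into nonzero summands of classes
$\beta$ and $\gamma$, then $(\beta,\gamma)\geq0$. By Proposition
\ref{Fundamental} this is impossible if $(\alpha,\alpha)<0$ or if $\alpha$ is
indivisible. These cases are therefore settled.

Finally let $\alpha=m\alpha_0$, with $\alpha_0$ indivisible and
$(\alpha_0,\alpha_0)=0$. By Propositions \ref{Fundamental}(2) and
\ref{Bricks}(1), every indecomposable module of class $\alpha_0$ is a brick. It
has self-extensions, so Proposition \ref{Bricks}(2) completes the proof.
\end{proof}

\section{Exceptional curves}

\subsection{Root system of an exceptional curve}

\subsubsection{}
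An \emph{exceptional curve} is given by its category of coherent sheaves. This
is a connected noetherian hereditary category $\cH$ with a tilting object and
with an autoequivalence $\tau$ such that $\Ext^1(X,Y)\cong\Hom(Y,\tau X)^*$
naturally. We use the following known facts; see \cite{Le1,Le2},
\cite[Chapter~0]{Ku}, and \cite{GL} for perpendicular categories.

\begin{enumerate}
\item[(a)] An indecomposable object either has finite length or is a
\emph{bundle}, that is, has no simple subobject. There is an additive function
$\rk:\cH\to\ZZ_+$ which vanishes exactly on the objects of finite length.
\item[(b)] The objects of finite length form a coproduct of uniserial
categories, called tubes. The simple objects of a tube form one finite
$\tau$-orbit. Only finitely many tubes have more than one simple object. We
number them by $i=1,\dots,s$, and denote their simple objects by
$S_{ij}=\tau^{-j}S_{i0}$, $0\leq j<p_i$. These objects are exceptional.
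\item[(c)] For any set of objects $S_{ij}$ with $j\neq0$, the objects $X$ with
$\Hom(X,S_{ij})=\Ext^1(X,S_{ij})=0$ for all members of the set form an exact
abelian subcategory closed under extensions. It is again an exceptional curve.
\item[(d)] Let $\cH'$ be the subcategory (c) for all $S_{ij}$ with $j\neq0$. It
has a tilting bundle $L\oplus L'$, where $L,L'$ are exceptional, $\rk L=1$ and
$\rk L'=\varepsilon\in\{1,2\}$. The endomorphism ring of $L\oplus L'$ is a tame
hereditary algebra with two simple modules. All indecomposable bundles in
$\cH'$ are exceptional, and $\Hom(L,S_{i0})\neq0$ for every $i$.
\item[(e)] Put $\delta=[L']-\varepsilon[L]$ and
$I=\{[L]\}\cup\{[S_{ij}]\mid j\neq0\}$. Then
$K_0(\cH)=\ZZ[I]\oplus\ZZ\delta$. The class $\delta$ lies in the radical of
$(\,,)$, and $\langle-,\delta\rangle$ is a nonzero multiple of $\rk$. The sum
of the simple objects of any tube has as its class a nonzero multiple of
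$\delta$.
\end{enumerate}

\subsubsection{}\label{Coordinates}
The set $I$ is a Cartan datum. Its graph is a star with centre $[L]$ and with
arms $[S_{i1}],\dots,[S_{i,p_i-1}]$ of type $A$. We write
\[
\alpha=\bar\alpha+n\delta,\qquad
\bar\alpha=r[L]+\sum_{i}\sum_{j\neq0}a_{ij}[S_{ij}]\in\ZZ[I],
\]
so that $r=\rk\alpha$. With the convention $a_{ip_i}=0$, Serre duality gives
\begin{equation}\label{Arms}
\langle\alpha,S_{ij}\rangle=(a_{ij}-a_{i,j+1})\dim\End S_{ij}\qquad(j\neq0).
\end{equation}
If $X$ is a bundle, then $\Ext^1(X,S_{ij})=0$. So the coordinates of its class
satisfy $a_{i1}\geq a_{i2}\geq\dots\geq0$. If they all vanish, then $X\in\cH'$.

\subsubsection{}\label{CurveRoots}
Let $\Pi$ consist of $[L]$, $[L']$ and all $[S_{ij}]$, including $j=0$. Let $W$
be the group generated by the reflections in the elements of $\Pi$. The real
and imaginary roots of $\cH$ are
\[
R^{\re}=W\,\Pi,\qquad
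R^{\im}=\{\alpha\neq0\mid\bar\alpha\in R^{\im}(I)\cup\{0\}\}.
\]
Both sets are stable under $\pm W_I$. For algebraically closed $k$ they are the
roots of the loop algebra considered in \cite{CB3}. In general the root system
is twisted. For example, if $\varepsilon=2$, the real root $[L']$ lies over
$2[L]$, which is not a root of $I$.

\subsection{Indecomposable sheaves}

\subsubsection{}\label{Homogeneous}
Theorem \ref{AlgebraTheorem} applies to $D^b(\cH')$, by (d). The objects $L$
and $L'$ correspond to the two indecomposable projective modules. Hence the
real roots of $\cH'$ are the translates of $[L]$ and $[L']$ under the group
generated by $\sigma_{[L]}$ and $\sigma_{[L']}$. Its imaginary roots are the
nonzero multiples of $\delta$. The product $\sigma_{[L]}\sigma_{[L']}$ fixes
$\delta$ and sends $[L]$ to $[L]-(2/\varepsilon)\delta$. It follows that every
$[L]+n\delta$ is a real root, and so is the class of a bundle in $\cH'$.

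\subsubsection{}\label{Tubular}
\begin{proposition}
Let $\alpha$ be indivisible in $K_0(\cH)$, with $\bar\alpha\in\cF$ and
$(\alpha,\alpha)=0$. Then every indecomposable $X\in\cH$ of class $\alpha$ is a
brick.
\end{proposition}

\begin{proof}
The arms are of finite type, so $\rk\alpha>0$ and $X$ is a bundle. Let $\cH''$
be the subcategory (c) for those $S_{ij}$, $j\neq0$, which are not in
$\Supp\bar\alpha$. By \eqref{Arms}, it contains $X$, and the classes of its
objects lie in $\ZZ[\Supp\bar\alpha]\oplus\ZZ\delta$. We work in $\cH''$, and
$\tau$ now denotes its own translation.

Put $\theta=\langle\alpha,-\rangle$. By Proposition \ref{Fundamental}(2),
$\alpha$ is orthogonal to every class in $\cH''$ with respect to $(\,,)$. Hence
$\theta(\tau Y)=-\langle Y,\alpha\rangle=\theta(Y)$.

On subobjects of $X$ the function $\theta$ is bounded by $\dim\End X$. Let $X'$
be maximal among the subobjects on which it takes its largest value. Then
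$\theta\geq0$ on the quotients of $X'$, and $\theta<0$ on the nonzero
subobjects of $X/X'$ and of $\tau(X/X')$. So $\Hom(X',\tau(X/X'))=0$, and by
Serre duality $X'$ is a direct summand of $X$. Hence $\theta(X')=0$. In other
words $X$ is \emph{semistable}: $\theta(X)=0$, and $\theta\leq0$ on all its
subobjects. This property passes to kernels of endomorphisms and to summands.

If $X$ is not a brick, Proposition \ref{Bricks}(1) gives $Y\in\cH''$ with
$\theta(Y)=0$, $\langle Y,Y\rangle\leq0$ and $0<\rk Y<\rk X$. By Proposition
\ref{Fundamental}(2), $[Y]=y\alpha+z\delta$ with $y,z\in\QQ$. Then
$0=\theta(Y)=z\langle\alpha,\delta\rangle$, so $z=0$. As $0<y<1$, this
contradicts the indivisibility of $\alpha$.
\end{proof}

\subsubsection{}\label{CurveExistence}
\begin{proposition}
If $\bar\alpha\in\cF$, then $\cT_\alpha(\cH)$ is nonempty, and it is infinite
if $k$ is.
\end{proposition}

\begin{proof}
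We use the coordinates of \ref{Coordinates}; here $r>0$. By \ref{Homogeneous},
$r[L]+n\delta$ is the class of a bundle in $\cH'$. By \ref{General} it is the
class of a general bundle $Y\in\cH'$, which is rigid by (d). In the same way
$\sum a_{ij}[S_{ij}]$ is the class of a general object $T$ all of whose
composition factors are among the $S_{ij}$ with $j\neq0$. An indecomposable
summand of $T$ in the $i$-th tube has length less than $p_i$, so it is
exceptional. Thus $T$ is rigid too.

Apply Proposition \ref{General} to $Y$ and $T$. Since $(\alpha,\alpha)\leq0$,
no extension is rigid. We obtain a general extension $X$ of class $\alpha$, and
infinitely many if $k$ is infinite.

Suppose that such an $X$ splits into nonzero summands of classes $\beta$ and
$\gamma$. Then $\langle\beta,\gamma\rangle\geq0$ and
$\langle\gamma,\beta\rangle\geq0$. By Proposition \ref{General}(1), $\bar\beta$
and $\bar\gamma$ are nonzero elements of $\ZZ_+[I]$. Proposition
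\ref{Fundamental} shows that $(\alpha,\alpha)=0$ and $\beta=y\alpha+z\delta$
with $0<y<1$. Hence $(\beta,\gamma)=0$, and so
$0=\langle\gamma,\beta\rangle=z\langle\alpha,\delta\rangle$. Therefore $z=0$
and $\alpha$ is divisible.

This proves the proposition unless $\alpha=m\alpha_0$ with $m>1$, $\alpha_0$
indivisible and $(\alpha_0,\alpha_0)=0$. In that case apply Propositions
\ref{Tubular} and \ref{Bricks}(2) to the indecomposable bundles of class
$\alpha_0$.
\end{proof}

\subsubsection{}\label{CurveTheorem}
We can now prove the main theorem for curves.

\begin{theorem}
Let $\cH$ be an exceptional curve over $k$, and let $\alpha\in K_0(\cH)$.
\begin{enumerate}
\item $\cT_\alpha(\cH)$ is nonempty if and only if
$\alpha\in R^{\re}\cup R^{\im}$.
\item If $\alpha\in W[E]$, where $E$ is one of $L$, $L'$, $S_{ij}$, then
$\cT_\alpha(\cH)$ has one element. Its residue algebra is isomorphic to
$\End E$.
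\item If $\alpha\in R^{\im}$ and $k$ is infinite, then $\cT_\alpha(\cH)$ is
infinite.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{ReflectionTheorem}, $\cT_\alpha\approx\cT_{\pm w\alpha}$ for
$w\in W$.

For (2) we must show that $\cT_{[E]}=\{E\}$. If $E$ is $L$ or $L'$, this
follows from \ref{Coordinates} and \ref{Homogeneous}. An indecomposable sheaf
of class $\pm[S_{ij}]$ has rank zero and pairs nontrivially with $S_{ij}$, so
it lies in the $i$-th tube. By (e) the simple objects of this tube have
linearly independent classes. Hence the sheaf is $S_{ij}$.

Let $\alpha\in R^{\im}$. Applying $\pm W_I$ we may assume that $\bar\alpha=0$
or $\bar\alpha\in\cF$. Existence and (3) then follow from \ref{Homogeneous} and
Proposition \ref{CurveExistence} respectively.

Conversely, consider the set
$\Sigma=\{\bar\alpha\mid\cT_\alpha\neq\emptyset\}$, which is stable under
$\pm W_I$. For a bundle, $\bar\alpha$ is nonnegative with connected support, by
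\ref{Coordinates}. For an indecomposable object of finite length, (b) and (e)
show that $\bar\alpha$ is zero or, up to sign, a sum of consecutive vertices of
an arm. So Proposition \ref{Height} applies. Given $\alpha$ with
$\cT_\alpha\neq\emptyset$, we may therefore assume one of the following.
\begin{itemize}
\item $\bar\alpha\in\cF\cup\{0\}$. By (a), (b) and (e) no indecomposable object
has class zero, so $\alpha\in R^{\im}$.
\item $\bar\alpha$ is a positive multiple of $[L]$. By \ref{Coordinates} and
\ref{Homogeneous}, $\alpha$ is a real root of $\cH'$, so $\alpha\in R^{\re}$.
\item $\bar\alpha$ is a positive multiple of some $[S_{ij}]$. Then $\pm\alpha$
is the class of a uniserial object in the $i$-th tube whose length is not
divisible by $p_i$. This is a real root of the system of type $A^{(1)}_{p_i-1}$
with simple roots $[S_{i0}],\dots,[S_{i,p_i-1}]$, so $\alpha\in R^{\re}$.
\end{itemize}
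In each case $\alpha$ is a root.
\end{proof}

\subsubsection{}
We conclude with a consequence which does not mention roots.

\begin{corollary}
Let $\cH$ be a hereditary category with a tilting object over any field, and
let $X\in D^b(\cH)$ be indecomposable.
\begin{enumerate}
\item If $\langle X,X\rangle>0$, then $X$ is the only indecomposable object of
its class up to even shift, and
$\dim\Hom(X,X[1])=\dim\rad\End X$.
\item If $\langle X,X\rangle\leq0$, then every positive multiple of $[X]$ is
the class of an indecomposable object.
\end{enumerate}
In particular, over a tilted or a canonical algebra, an indecomposable module
on which the Euler form is positive is determined among indecomposable modules
by its composition factors.
\end{corollary}

\begin{proof}
We may assume that $\cH$ is connected. By \cite{HR} it is derived equivalent to
a hereditary algebra or to an exceptional curve, so Theorem
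\ref{AlgebraTheorem} or Theorem \ref{CurveTheorem} applies. In case (1), $[X]$
is a real root. It is conjugate to the class of an exceptional object $E$ whose
endomorphism ring is the residue algebra of $X$. Hence
$\langle X,X\rangle=\langle E,E\rangle=\dim\End X-\dim\rad\End X$. In case (2),
$[X]$ is an imaginary root, and so are its positive multiples.
\end{proof}

\end{document}
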